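\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\bS{\mathbb{S}}
\def\cS{\mathscr{S}}
\def\cC{\mathscr{C}}
\def\cL{\mathscr{L}}
\def\cV{\mathscr{V}}
\def\cO{\mathcal{O}}
\def\cT{\mathcal{T}}
\def\cN{\mathcal{N}}
\def\cW{\mathcal{W}}
\def\cI{\mathcal{I}}
\def\fa{\mathfrak{a}}
\def\fb{\mathfrak{b}}
\def\fm{\mathfrak{m}}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\id}{id}

\title[Cobordism of derived orbifolds]{An $E_\infty$ splitting of the complex cobordism of derived orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the map from $MU$ to the cobordism spectrum of stably complex derived orbifolds has a retraction in $E_\infty$ ring spectra. This answers a question of Abouzaid and Bai. We also show that complex varieties have a resolution of singularities which commutes with both smooth morphisms and cartesian products.
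\end{abstract}

\section{Introduction}

Derived orbifolds are the geometric objects behind homotopical equivariant cobordism. For a finite group $G$, an element of tom Dieck's ring $(MU_G)_*$ is represented by the zero locus of an equivariant section of a vector bundle, and the section usually cannot be made transverse. The quotient of such a zero locus by $G$ is the local model of a derived orbifold. Allowing all finite groups at once, one obtains a cobordism theory $D$, which Pardon \cite{pardon2} related to global Thom spectra. The same objects occur in symplectic topology as moduli spaces of holomorphic curves. A map from $D$ to a spectrum $E$ gives these moduli spaces fundamental classes in $E$-theory. The boundary of one moduli space is made of products of others, so one wants the map to preserve products, and to do so coherently.

\vspace{3mm}
For integral homology, fundamental classes were proposed by Fukaya and Ono \cite{fo} and developed by Parker \cite{parker} and by Bai and Xu \cite{bx1}, who also established a product formula \cite{bx2}. For Morava $K$-theories, they were constructed in \cite{abl1,ams}. The universal complex oriented case is $E=MU$. Here Abouzaid and Bai \cite{ab} proved that the inclusion of manifolds in derived orbifolds splits as a map of homology theories, linearly over $MU_*$. They perturb the section by polynomials and resolve the singularities of its zero locus. As they point out, none of the resolution methods they use is compatible with products. They ask whether the splitting can be achieved by a map of $E_\infty$ ring spectra \cite[Section 1.3]{ab}, a question motivated by the construction of Floer homotopy types over $MU$. We know of no earlier splitting which is multiplicative even on coefficient rings.

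\vspace{3mm}
We show that the answer is yes: {\em the $E_\infty$ ring map $MU\to D$ has an $E_\infty$ retraction} (Theorem \ref{tmain}). The question in \cite{ab} is posed in anticipation of an $E_\infty$ refinement of the associative ring spectrum of \cite{abl2}, so a model of $D$ has to be fixed. We use the spectrum of classifying spaces of families of derived orbifolds, with the multiplication given by cartesian product. The proof rests on a result in algebraic geometry which we have not seen elsewhere: {\em there is a resolution of singularities, functorial for smooth morphisms, with $\Res(X\times Y)=\Res(X)\times\Res(Y)$} (Theorem \ref{tres}).

\vspace{3mm}
Our approach has some resemblance to the calculation of $(MU_{\Sigma_3})_*$ by Hu, Kriz and Lu \cite{hkl}. They separate the isotropy groups, describe the piece belonging to each one, and are left with a problem of algebra, which they interpret by repeated blowing up. Each comparison of spectra below is checked at one isotropy group $H$ at a time. There it becomes a statement about representations of $H$, or about the geometric fixed points $S^{W^H}$ of a representation sphere. What remains is again a problem about blow-ups. The polynomial models in which it is posed come from \cite{fo,parker,bx1}, and the idea of resolving them comes from \cite{ab}.

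\vspace{3mm}
In Section \ref{s1}, we define $D$ and map it to the universal ring carrying multiplicative fundamental classes. In Section \ref{s2}, we show that this ring can be computed from linear charts. Section \ref{s3} replaces the sections in these charts by polynomials and treats the trivial isotropy group. Section \ref{s4} treats all isotropy groups and contains the main theorem. The resolution of singularities is constructed in Section \ref{s5}, which is independent of the rest.

\section{The cobordism spectrum of derived orbifolds}\label{s1}

We work in $\infty$-categories. We write $\bS$ for the sphere spectrum and $F(-,-)$ for function spectra. The colimit of a symmetric monoidal functor to spectra is an $E_\infty$ ring, naturally in symmetric monoidal functors and transformations.

Manifolds are second countable and without boundary. A {\em cell} is a manifold diffeomorphic to some $\R^k$. The {\em shape} of a presheaf of spaces $\Phi$ on manifolds, or on cells, is $|\Phi(\Delta^\bullet)|$, where $\Delta^k$ is the affine $k$-simplex. The shape preserves colimits and finite products, sends a manifold to its homotopy type, and inverts stalkwise equivalences. If $\Phi$ is a sheaf on manifolds, then homotopy classes of maps from $M$ to its shape are concordance classes in $\Phi(M)$ \cite{bbp}.

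\vspace{3mm}
For derived manifolds, we refer to \cite{spivak,steffens}. Ours are always quasi-smooth. A {\em derived orbifold} $X$ is a separated, second countable stack which is locally $[s^{-1}(0)/G]$. Here $G$ is finite, $s:U\to W$ is a smooth equivariant map from a manifold to a representation, and the zero locus is derived. The coarse space $|X|$ is locally compact Hausdorff. The tangent complex $T_X$ is locally $[TU\to W]$, in cohomological degrees $0,1$. We use three basic facts about a derived manifold $X$.
\begin{enumerate}
\item[(F1)] The space of maps from $X$ to a real vector space $V$ is $\Omega^\infty\Gamma(X,\cO_X\otimes V)$.
\item[(F2)] A map of derived manifolds which induces an equivalence of tangent complexes at $z$ is an open embedding near $z$.
\item[(F3)] Let $e:X\to U$ be a map to a manifold, with $de$ injective on $H^0$ at $z$. Then near $z$, the map $e$ is a closed embedding, the cofiber $\cN$ of $de$ is a vector bundle, and the fiber $\cI$ of $\cO_U\to e_*\cO_X$ is connective. Differentiation $\pi_0\cI_z\to\cN_z^*$ is onto.
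\end{enumerate}

A {\em family} is any map $X\to M$ from a derived orbifold to a manifold. Its dimension is the virtual rank of $T_{X/M}$. Families can be pulled back along all smooth maps. Let $I=[0,1]$, and give $X\times I$ the structure sheaf restricted from $X\times\R$. Let $T$ be a perfect complex of amplitude $[0,1]$ on $X$. A {\em complex structure} on $T$ cons, by definition, of a perfect complex $\cT$ of amplitude $[0,1]$ on $X\times I$, an equivalence $\cT_0\simeq T$, and an $\cO_X\otimes\C$-module structure on $\cT_1$. This is a stable notion, since one can add an acyclic complex $[N=N]$ and then scale the differential to zero.

\vspace{3mm}
For a finite set $n$, consider the sheaf which assigns to $M$ the space of proper families $X\to M$ of dimension $-|n|$, with a complex structure on $T_{X/M}\oplus\R^n$. Let $D_n$ be its shape, based at the empty family. Cartesian product makes $(D_n)$ a commutative monoid in symmetric sequences. The family $\{0\}\subset S^1=\R\cup\{\infty\}$, with complex structure $\cT_t=[\R\xrightarrow{t}\R]$, defines
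$$\tau:S^1\to D_1.$$
So we have a commutative symmetric ring spectrum, and we let $D$ be the associated $E_\infty$ ring. By \cite{bbp}, $[M,D_n]$ is the set of cobordism classes of such families. This is Quillen's geometric description of a cobordism theory \cite{quillen}, with derived orbifolds as cycles, and its suspension isomorphism is multiplication by $\tau$. Thus $D$ represents the cobordism of stably complex derived orbifolds.

In \cite{ab}, the cycles are global charts, that is, orbifolds with a vector bundle and a section. Such charts exist for compact derived orbifolds as a consequence of \cite{pardon1}. To apply our result to the groups of \cite{ab}, one needs only the multiplicative transformation which takes a chart to its derived zero locus.

Let $D^{man}\to D$ be the $E_\infty$ ring obtained by allowing only derived manifolds. A derived manifold can be perturbed to a manifold \cite{spivak}, so $D^{man}$ represents Quillen's geometric complex cobordism. In other words, zero loci of sections of line bundles define a complex orientation, and the corresponding map of homotopy ring spectra
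\begin{equation}\label{ept}
MU\to D^{man}
\end{equation}
is an equivalence. We shall see that its inverse is an $E_\infty$ map.

To construct maps out of $D$, we use the $E_\infty$ ring
\begin{equation}\label{eA}
A=\bigoplus_{n\geq0}F(S^n,\Sigma^\infty_+D_n)_{h\Sigma_n}
=\colim_{(n,X\to M)}F(S^n,\Sigma^\infty_+M).
\end{equation}
The morphisms of the indexing category consist of bijections and pullback squares. The passage from $(D_n)$ to $D$ amounts to two operations on $A$. One kills the idempotent $[\emptyset]$, which replaces $\Sigma^\infty_+$ by $\Sigma^\infty$. Then one sets $\tau=1$, by base change from the free $E_\infty$ ring on $\tau$ to $\bS$. Hence an $E_\infty$ map out of $A$ which sends $[\emptyset]$ to $0$ and $\tau$ to $1$ factors through $D$.

\vspace{3mm}
Next we describe where fundamental classes of nonproper families live. Let $\cL$ be the category of continuous maps $f:Z\to M$, with $Z$ locally compact Hausdorff and $M$ a manifold. A morphism to $f':Z'\to M'$ consists of a smooth map $g:M\to M'$, an open subset of $M\times_{M'}Z'$, and a proper map over $M$ from this subset to $Z$. Put
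$$K(Z\to M)=p_\sharp f_!\bS.$$
Here $f_!$ is direct image with proper supports for sheaves of spectra, and $p_\sharp$ is left adjoint to the constant sheaf functor on $M$. See \cite{volpe} for these operations.

This defines a symmetric monoidal functor on $\cL$. Indeed, for fixed $M$, the sheaf $f_!\bS$ is the reduced direct image of $\bS$ from the fiberwise one-point compactification. By proper base change and the K\"unneth formula, it gives a symmetric monoidal functor from $\cL$ to the category of pairs $(M,\mathcal F)$, whose morphisms are maps $\mathcal F\to g^*\mathcal F'$. On that category, $p_\sharp$ is the left adjoint of the inclusion of the fiber over a point, and it preserves external products. The following properties come from the definition and from Poincar\'e duality for $\R^k$.
\begin{enumerate}
\item[(K1)] $K(Z\to M)$ is a cosheaf in open subsets of $Z$. It is unchanged if $M$ is replaced by an open set containing the image of $Z$.
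\item[(K2)] For a closed subset, $K(Z\subset M)=\Sigma^\infty M/(M\smallsetminus Z)$, the homotopy cofiber.
\item[(K3)] $K(Z\to\R^k)\simeq F(Z^+,\Sigma^\infty S^k)$ if $Z^+$ is a finite complex.
\end{enumerate}

Let $\cS$ be the category of families of dimension $0$, not necessarily proper, with a complex structure on $T_{X/M}$. A morphism is a smooth map $g:M\to M'$ together with an open embedding $X\to g^*X'$ identifying the complex structures. Let $\cS_1\subset\cS$ be the subcategory of derived manifolds. Passage to the coarse space is a symmetric monoidal functor $\cS\to\cL$, so
$$K(\cS)=\colim_{(X\to M)\in\cS}K(|X|\to M)$$
is an $E_\infty$ ring. We define $K(\cS_1)$ in the same way. An $E_\infty$ map $K(\cS)\to E$ is a system of $E$-valued fundamental classes, coherently compatible with restriction, base change and products.

\begin{proposition}\label{pD}
There is an $E_\infty$ ring map $D\to K(\cS)$ which, on the term of \eqref{eA} indexed by $(n,X\to M)$, is
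\begin{equation}\label{eDK}
F(S^n,\Sigma^\infty_+M)=K(M\times\R^n\to M)\to K(|X|\times\R^n\to M).
\end{equation}
\end{proposition}

\begin{proof}
The family $X\times\R^n\to M$ lies in $\cS$, and \eqref{eDK} is induced by the proper map $|X|\to M$. It is a symmetric monoidal transformation, so it gives $A\to K(\cS)$. The empty family goes to $0$.

To find the image of $\tau$, consider the family $\R^2\to\R^2$, $(v,a)\mapsto(av,a)$, with complex structure
$$\cT_t=[\R\xrightarrow{a+t(1-a)}\R].$$
By (K3), $K$ of this family is $\bS$, generated by the identity of $S^2$. The same holds for its restriction to each value of $a$, with the identity of $S^1$, and the inclusion of the restriction preserves the generator. At $a=0$, the generator is the image of $\tau$. At $a=1$, it comes from the unit object of $\cS$. Thus $\tau$ goes to $1$.
\end{proof}

\section{The reduction to linear charts}\label{s2}

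For complex representations $V,W$ of a finite group $G$, the equivariant complex polynomial maps $V\to W$ form a coherent sheaf $\cW$ on the affine variety $V/G$. A {\em chart} $\lambda$ consists of the following data:
\begin{enumerate}
\item a cell $M$, a finite group $G$, and complex representations $V,W$ of $G$ of equal dimension;
\item an invariant open set $U\subset M\times V$ and a smooth equivariant map $s:U\to W$;
\item a smooth equivariant map $\delta:U\times I\to Hom_\R(V,W)$, such that $\delta_0$ is the derivative of $s$ along $V$ and $\delta_1$ is complex linear;
\item a finite-dimensional complex vector space $P$ of equivariant polynomial maps $V\to W$ which generates $\cW$ on the image of $U$ in $V/G$.
\end{enumerate}

A {\em stabilization} $(V,W)\to(V',W')$ is an isomorphism class of triples
$$(N,\;V\oplus N\cong V',\;W\oplus N\cong W')$$
in complex representations of $G$. If there are any, they form a homogeneous space of $GL_G(V')\times GL_G(W')$. A morphism $\lambda\to\lambda'$ consists of a smooth map $g:M\to M'$, an injective homomorphism $G\to G'$, and a smooth family of $G$-equivariant stabilizations parametrized by $M$. Using this family to identify $V'$ with $V\oplus N$ and $W'$ with $W\oplus N$, we impose two conditions.
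\begin{enumerate}
\item[(a)] Some invariant neighborhood $\widetilde U$ of $U\times0$ in $U\times N$ lies in $g^*U'$ and gives an open embedding $[\widetilde U/G]\to[g^*U'/G']$. On $\widetilde U$, we have $s'=s\oplus\id_N$ and $\delta'=\delta\oplus\id_N$.
\item[(b)] At every point of $M$, we have $p\oplus\id_N\in P'$ for all $p\in P$.
\end{enumerate}
The $2$-morphisms are given by conjugation by elements of $G'$.

The resulting category $\cC$ is symmetric monoidal. We multiply the $M$'s, $G$'s and $U$'s, and take direct sums of the other data. In particular, $P_1\oplus P_2$ consists of the maps $p_1\oplus p_2$. It satisfies (4), because the sheaf belonging to the product is $(\cW_1\boxtimes\cO)\oplus(\cO\boxtimes\cW_2)$. We have a symmetric monoidal functor
$$X:\cC\to\cS,\qquad X_\lambda=([s^{-1}(0)/G]\to M),\qquad \cT=[V\xrightarrow{\delta}W].$$
Let $\cC_1\subset\cC$ consist of the charts in which $G$ is trivial and $P$ contains the constant maps. We write $K(\cC;X)$ for the colimit of $K(X_\lambda)$, and similarly for other functors of $\lambda$.

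\begin{theorem}\label{tchart}
The $E_\infty$ ring maps $K(\cC;X)\to K(\cS)$ and $K(\cC_1;X)\to K(\cS_1)$ are equivalences.
\end{theorem}

\begin{proof}
We treat the first map. The proof for the second is the same, with all groups trivial.

\vspace{2mm}
{\em Step 1: Localization at a point.} Extend $K$ to a colimit-preserving functor on presheaves of spaces on $\cS$. The map in question is its value on $\Psi\to *$, where $\Psi(x)$ is the classifying space of the category of pairs $(\lambda,x\to X_\lambda)$.

An {\em open piece} of $x=(X\to M)$ is a family $X'\to M'$ with $X'\subset X$ and $M'\subset M$ open. Say that open pieces cover $x$ if they cover $X$. This is a Grothendieck topology, and $K$ factors through sheafification by (K1). The small topos of $x$ is that of $|X|$. This space has locally finite covering dimension, so equivalences of sheaves are detected on stalks \cite[Sections 7.2.1, 7.2.3]{htt}.

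For a cell $B$, write $x\times B=(X\times B\to M\times B)$. Since $K(x\times\R)\simeq K(x)$, the functor $K$ inverts $\R$-homotopy equivalences of presheaves. As in \cite[Section 2.3]{mv}, it therefore inverts $\Psi\to|\Psi(-\times\Delta^\bullet)|$. So it suffices to show that for every $x$ and $z\in|X|$, the presheaf on cells
\begin{equation}\label{ePhi}
B\mapsto\colim_{x'\ni z}\Psi(x'\times B)
\end{equation}
has contractible shape. Here $x'=(X'\to M')$ runs through the open pieces containing $z$, and we may take $M'$ to be a cell.

\vspace{2mm}
{\em Step 2: Passage to the isotropy group.} Let $H$ be the isotropy group of $z$. Near $z$, write $X=[\widetilde X/H]$ with $z\in\widetilde X$ fixed. We simplify the categories occurring in \eqref{ePhi} four times. Each simplification is natural in $B$ and preserves the classifying space on stalks in $B$, and hence preserves the shape.

First, we may assume that the base of the chart is $M'\times B$. Indeed, pulling a chart back to this base is right adjoint to the inclusion of such charts.

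Second, we may replace charts and their morphisms by their germs along $z\times B$. Indeed, locally in $B$, every finite diagram of germs is realized after shrinking $x'$ and the sets $U$, uniquely up to further shrinking.

Third, we may assume that $G=H$. To see this, lift the image of $z$ to $v\in V$, which identifies $H$ with $G_v$. Restrict the action to $H$, restrict $U$ to a slice at $v$, and keep $V,W,P$. The map $V/H\to V/G$ is \'etale at $v$, and the sheaf $\cW$ for $G$ pulls back to the one for $H$ there. So the result is a germ of a chart. This operation is right adjoint to the inclusion of the germs for which $BH\to BG$ is an equivalence.

Fourth, we may forget $P$. The possible choices of $P$ form a nonempty filtered set. As the group is now fixed, condition (b) holds for any given morphism after enlarging $P'$. Thus the choices can be made on any finite diagram, uniquely up to enlargement.

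Call the resulting category $Ch(B)$. An object consists of representations $V,W$ of $H$, germs $s,\delta$, and an equivariant identification of the germ of $\widetilde X\times B$, with its complex structure, with $s^{-1}(0)$. The morphisms are germs of families of stabilizations. For the rest of the proof, all maps are $H$-equivariant germs along $z\times B$ or $z\times B\times I$.

\vspace{2mm}
{\em Step 3: The embeddings.} Let $Emb(B)$ be the category of triples $(V,e,\epsilon)$ of the following kind. We have maps $e:\widetilde X\times B\to V$ and $\epsilon:\cT\to V$, together with an identification $\epsilon_0\simeq de$ and a complex linear structure on $\epsilon_1$. We require $\epsilon$ to be injective on $H^0$ at all points of $z\times B\times I$. The morphisms are germs of families, parametrized by $M\times B$, of complex linear injections with chosen complement.

Such triples exist. For each $t\in I$, we can find a triple satisfying the injectivity condition at $(z,t)$, by extending an injection and cutting it off. By compactness of $I$, a finite direct sum of these satisfies it everywhere.

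Let $Y$ be the shape of $B\mapsto|Emb(B)|$. For two triples, we have the natural morphism
$$(V,e,\epsilon)\to(V\oplus V',e\oplus0,\epsilon\oplus0)$$
and the natural homotopy $(V\oplus V',e\oplus ae',\epsilon\oplus a\epsilon')$, $a\in\R$. Thus the first projection $Y\times Y\to Y$ is homotopic to the direct sum map. So is the second. Since $Y$ is nonempty, it is contractible.

\vspace{2mm}
{\em Step 4: The equations.} The forgetful functor $Ch(B)\to Emb(B)$ is a left fibration, because the complement $N$ determines the stabilization $W\oplus N$. Consider nerves degree by degree, and write each term of the nerve of $Emb$ as a colimit of representable presheaves. We see that it suffices to fix $(V,e,\epsilon)\in Emb(B)$ and to show that the presheaf of its lifts, on cells over $B$, has contractible shape.

Let $\cN$ be the cofiber of $\epsilon$. It is a vector bundle on the germ of $\widetilde X\times B\times I$, and it is complex at $t=1$. Let $\cI$ be the ideal of the embedding into $M\times B\times V$, as in (F3). For a fixed $W$, a lift consists of:
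\begin{itemize}
\item a map $s$ with a nullhomotopy of its restriction to $\widetilde X\times B$, that is, a section of $\cI\otimes W$;
\item a map $\phi:\cN\to W$, identified with the derivative of this section at $t=0$, and complex linear at $t=1$;
\item an extension $\delta$ of $V\to\cN\to W$ from $\widetilde X\times B$ to $M\times B\times V$, satisfying (3) compatibly with these identifications.
\end{itemize}
By (F2), the only further condition is that the restriction $\phi_z$ of $\phi$ to $z\times B\times I$ be invertible.

Without this condition, the data are linear: by (F1), they form $\Omega^\infty$ of a sheaf of real modules. The linear map taking them to $\phi_z$ is locally onto the maps which are complex linear at $t=1$. Indeed, by (F3) we can lift the value at $t=0$ to a section of $\cI\otimes W$. We then extend $\phi_z$ to $\phi$, and correct the values at the two ends by a term which is affine in $t$ and vanishes along $z$. We extend to $\delta$ and correct the ends in the same way. Averaging makes all choices equivariant.

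So the lifts with a given invertible $\phi_z$ form a torsor under a module. A module has contractible shape, by scaling. Hence the lifts with fixed $W$ have the shape of the presheaf of invertible $\phi_z$'s. This presheaf is empty unless $W$ is isomorphic to the fiber of $\cN$ at $(z,1)$. In that case it retracts, by contracting $I$ to $1$, onto a torsor under $GL_H(W)$.

Finally, to let $W$ vary, we take homotopy orbits under the germs of maps $M\times B\to GL_H(W)$. These form a presheaf of groups with shape $GL_H(W)$. The result is contractible.
\end{proof}

\section{The fundamental classes of derived manifolds}\label{s3}

We begin by eliminating the section $s$ from an arbitrary chart. The tool is the following observation.

\begin{lemma}\label{laff}
Let $f:T\to M$ be an object of $\cL$, with $T$ of finite covering dimension. Let $B\subset B'$ be real affine spaces. Let $Z'\subset T\times B'$ be closed, and suppose that each fiber $Z'_u$, $u\in T$, is an affine subspace which meets $B$ transversally. Put $Z=Z'\cap(T\times B)$. Then
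$$K(Z\to M\times B)\to K(Z'\to M\times B')$$
is an equivalence.
\end{lemma}

\begin{proof}
For a projection along an affine space, the left adjoint of pullback is a shift of direct image with proper supports. It therefore commutes with $f_!$ and with base change. Thus our map is obtained by applying $p_\sharp f_!$ to a map of sheaves on $T$, whose stalk at $u$ is
$$\Sigma^\infty B/(B\smallsetminus Z_u)\to\Sigma^\infty B'/(B'\smallsetminus Z'_u).$$
This is an equivalence of spheres.
\end{proof}

For a chart $\lambda$, define two objects of $\cL$ by
\begin{align*}
Y_\lambda&=\{(u,a,p)\in U\times\R\times P\mid as(u)+p(u)=0\}/G\;\to\; M\times\R\times P,\\
Z_\lambda&=\{(u,p)\in U\times P\mid p(u)=0\}/G\;\to\; M\times P.
\end{align*}
A morphism of charts acts on the base of $Y_\lambda$ by
$$(m,a,p)\mapsto(g(m),\,a,\,p\oplus(1-a)\id_N).$$
The last entry lies in $P'$ by (b). This map takes the section $as+p$ to $(as+p)\oplus\id_N$. By (a), $Y_\lambda$ is therefore open in the pullback of $Y_{\lambda'}$, and $Y$ is a functor. Restriction to $(a,p)=(1,0)$ and to $a=0$ gives natural transformations
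\begin{equation}\label{ezig}
|X_\lambda|\to Y_\lambda\leftarrow Z_\lambda.
\end{equation}

Since $P$ generates $\cW$, evaluation at $u$ maps $P$ onto $W^{G_u}$. Also, $s(u)\in W^{G_u}$. So Lemma \ref{laff} applies with $T=U/G$, and the right hand map of \eqref{ezig} is an equivalence on $K$. In this case, both stalks in the proof of the lemma are the geometric fixed points $S^{W^{G_u}}$.

The functor $Z$ is symmetric monoidal. The diagonal of $\R$ makes $Y$ oplax symmetric monoidal, compatibly with \eqref{ezig}. By comparison with $Z$, its structure maps are equivalences on $K$, so $K\circ Y$ is symmetric monoidal. Using Theorem \ref{tchart}, we obtain $E_\infty$ ring maps
\begin{equation}\label{epoly}
K(\cS)\to K(\cC;Z),\qquad K(\cS_1)\to K(\cC_1;Z).
\end{equation}

\vspace{3mm}
Now let the group be trivial. Let $\cV$ be the category of quadruples $(M,V,W,P)$. Here $M$ is a cell, $V,W$ are complex vector spaces of any dimensions, and $P$ is a finite-dimensional space of polynomial maps $V\to W$ containing the constants. Morphisms are smooth maps of cells with families of stabilizations satisfying (b). Put
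$$J(M,V,W,P)=K\bigl(M\times\{(v,p)\mid p(v)=0\}\to M\times P\bigr).$$
Lemma \ref{laff}, applied to $W\subset P$, identifies this spectrum with $K(V\xrightarrow{0}W)=S^{W-V}$.

Every morphism induces an equivalence on $J$. To check this, we may assume that both cells are points. By the lemma, we may replace $P$ by $W$, and $P'$ by the affine subspace $(0\oplus\id_N)+W'$. The morphism then becomes the product of $V\xrightarrow{0}W$ with the inclusion of the origin in a family $N\xrightarrow{\cong}N$. This is an equivalence on $K$.

So $J$ is an $E_\infty$ map $|\cV|\to Pic(\bS)$. Forgetting $P$ does not change $|\cV|$, as in Step 2 above. What remains is the category of smooth families in Quillen's category $S^{-1}S$, where $S$ is the topological groupoid of complex vector spaces. Therefore the inclusion of the objects with $V=0$, $P=W$ is the group completion
$$\coprod_n BGL_n(\C)\to|\cV|\simeq\Z\times BU;$$
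see \cite{grayson,ss}. On these objects, (K2) identifies $J$ with the symmetric monoidal functor $W\mapsto S^W$. By the universal property of group completion, $J$ is the complex $J$-homomorphism, as an $E_\infty$ map.

The colimit of $J$ over the component where $\dim V=\dim W$ is thus $MU$, with its usual $E_\infty$ structure \cite{acb}. For $\lambda\in\cC_1$, the open inclusion $U\subset M\times V$ gives a symmetric monoidal transformation $K(Z_\lambda)\to J(M,V,W,P)$. We define
$$c_1:K(\cS_1)\to K(\cC_1;Z)\to MU.$$

\begin{proposition}\label{pman}
Let $s$ be a section of a complex line bundle $L$ over $M$. Give the family $s^{-1}(0)\times\C\to M$ the constant complex structure $[\C\xrightarrow{0}L]$. On this family, the $E_\infty$ ring map $c_1$ is the composite
$$\Sigma^{-2}\Sigma^\infty M/(M\smallsetminus s^{-1}(0))\xrightarrow{s}\Sigma^{-2}\Sigma^\infty M^L\to MU,$$
where the second map is the Thom class.
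\end{proposition}

\begin{proof}
Each open cell $M'\subset M$, with a trivialization $L|_{M'}\cong M'\times W$, gives a chart $\lambda$ with $V=\C$, $U=M'\times\C$, section $s$, $\delta=0$ and $P=W$. Inclusions of cells give morphisms of charts. By (K1), $K$ of the family is the colimit of these $K(X_\lambda)$. The colimit of the $K(Z_\lambda)$ is $\Sigma^{-2}\Sigma^\infty M^L$. It maps to $MU$ by the Thom class, because the functor to $\cV$ classifies $L-\C$.

In these charts, $X_\lambda$ is the pullback of $Z_\lambda$ along $m\mapsto(m,s(m))$. Likewise, $X_\lambda\times\R$ is the pullback of $Y_\lambda$ along $(m,a)\mapsto(m,a,(1-a)s(m))$. The latter gives a natural homotopy, which identifies \eqref{ezig} with the map induced by $s$.
\end{proof}

\section{The fundamental classes of derived orbifolds}\label{s4}

For a nontrivial group, $Z_\lambda$ is singular. We resolve it using the functor $\Res$ of Theorem \ref{tres} below.

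Let $(G,V,W,P)$ be as in a chart, and let $Q\subset V/G$ be the Zariski open set on which $P$ generates $\cW$. Let $Z_P\subset Q\times P$ be the quotient by $G$ of the zero scheme of $(v,p)\mapsto p(v)$. Its {\em free part}, where $G_v$ is trivial, is a vector bundle over the free part of $Q$. The free part is therefore smooth of dimension $\dim P$, or empty. Let $\overline Z_P\subset Z_P$ be its reduced closure, and put
$$R_P=\Res(\overline Z_P).$$
Then $R_P\to Z_P$ is proper, and $R_P\to P$ is a map of smooth varieties of the same dimension. Over $Q_1\times Q_2$, Theorem \ref{tres} gives
\begin{equation}\label{eprod}
R_{P_1\oplus P_2}=R_{P_1}\times R_{P_2}.
\end{equation}

The next lemma is a form of the comparison of polynomial models used in \cite{bx1,ab}.

\begin{lemma}\label{ltrans}
Let $V'=V\oplus N$ and $W'=W\oplus N$ as representations of $G$. Suppose that $\iota(p)=p\oplus\id_N$ maps $P$ into $P'$. Then over $Q\cap Q'$, the map $R_{P'}\to P'$ is transverse to $\iota$, and its pullback is $R_P$.
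\end{lemma}

\begin{proof}
Write $p'=(p'_W,p'_N)$ for the components of $p'\in P'$. Let $Y\subset V\times N\times P'$ be the zero scheme of $p'_N(v,n)$. Its points over $\iota(P)$ have the form $y=(v,0,\iota(p))$. Fix such a point lying over $Q\cap Q'$.

The derivative of $p'_N$ along $N$ at $y$ is the identity. So $Y\to V\times P'$ is \'etale at $y$, and it preserves the isotropy group of $y$. Consequently, a small affine neighborhood $\Omega$ of $y$ in $Y/G$ is \'etale over $Q\times P'$, and its preimage in $Y$ is the pullback of $V\to V/G$. The subscheme $\Omega_0\subset\Omega$ defined by $p'\in\iota(P)$ is an open subscheme of $Q\times P$.

Choose an affine retraction $\kappa:P'\to P$ of $\iota$. The expression $p'_W(v,n)-\kappa(p')(v)$ is a section of the pullback of $\cW$ to $\Omega$, and it vanishes on $\Omega_0$. Since $P$ generates $\cW$, this section is the evaluation of a regular map $b:\Omega\to P$ which vanishes on $\Omega_0$. The projection to $Q$, together with $\kappa+b$, defines
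$$r:\Omega\to Q\times P.$$
This is a map of smooth $Q$-schemes, and it is the identity on $\Omega_0$. It is therefore smooth along $\Omega_0$, and after shrinking $\Omega$ it is smooth.

By construction, $Z_{P'}\cap\Omega=r^{-1}(Z_P)$, and the free parts correspond. Their reduced closures correspond as well, since $r$ is smooth. Hence $R_{P'}$ is the pullback of $R_P$ along $r$ over $\Omega$. Restricting to $\Omega_0$, we obtain $P\times_{P'}R_{P'}=R_P$ as schemes. This fiber product is smooth of the expected dimension, so it is transverse.
\end{proof}

For a chart $\lambda$, let $R_\lambda\to M\times P$ be the part of $M\times R_P$ which lies over $U/G$. Its relative tangent complex $[TR_P\to P]$ is complex linear, so $R_\lambda$ is an object of $\cS_1$.

\begin{lemma}\label{lfun}
The assignment $\lambda\mapsto R_\lambda$ is a symmetric monoidal functor $\cC\to\cS_1$. The proper maps from $R_\lambda$ to $Z_\lambda$ define a symmetric monoidal transformation $Z\to R$ in $\cL$.
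\end{lemma}

\begin{proof}
At a point $m\in M$, a morphism $\lambda\to\lambda'$ is a stabilization for $G$, followed by enlargement of the group to $G'$ with $V',W',P'$ fixed. Lemma \ref{ltrans} applies to the stabilization. By (a), enlarging the group does not change isotropy groups at the points concerned. So $V'/G\to V'/G'$ is \'etale there, and $\cW$, $Z_{P'}$ and $R_{P'}$ all pull back. Thus $R_{\lambda'}$ is transverse to $M\times P\to M'\times P'$. For each $m$, the part of its pullback over the open subset $Z_\lambda$ is biholomorphically identified with $R_\lambda$.

These identifications are smooth in $m$. To check this, we may replace $G'$ by $G$. By Lemma \ref{ltrans}, we may also enlarge $P'$ to the space of all equivariant polynomial maps of degree at most some large number. Then the group $\Gamma=GL_G(V')\times GL_G(W')$ acts on $\overline Z_{P'}$. The action map is smooth, so the action lifts algebraically to $R_{P'}$. Locally on $M$, the family of stabilizations is obtained from a constant one by a smooth map to $\Gamma$. This proves smoothness. The induced equivalence of relative tangent complexes is computed for each $m$ separately, so it is complex linear.

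All these maps are determined by their restrictions to the dense free parts, over which $\Res$ is an isomorphism. They are therefore compatible with composition, with $2$-morphisms, and with the isomorphisms \eqref{eprod}. For the same reason, the isomorphisms \eqref{eprod} are associative, commutative and unital.
\end{proof}

We can now define an $E_\infty$ ring map
\begin{equation}\label{ec}
c:K(\cS)\to K(\cC;Z)\to K(\cC;R)\to K(\cS_1)\xrightarrow{c_1}MU,
\end{equation}
using \eqref{epoly} and Lemma \ref{lfun}.

Let us evaluate $c$ on the family of Proposition \ref{pman}. For the charts in its proof, $R_\lambda=Z_\lambda$. These are open pieces of the family associated with the tautological section of $L$ over its own total space. By Proposition \ref{pman}, $c_1$ is the Thom class on that family. So $c$, like $c_1$, takes the zero locus of $s$ to the Thom class pulled back along $s$.

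It follows that the composite of \eqref{ept} with
\begin{equation}\label{ecomp}
D^{man}\to D\to K(\cS)\xrightarrow{c}MU
\end{equation}
is a ring map which preserves the Euler classes of line bundles. Such a map $MU\to MU$ is homotopic to the identity. Thus the $E_\infty$ map \eqref{ecomp} is inverse to \eqref{ept}, and we arrive at the main theorem.

\begin{theorem}\label{tmain}
The Pontryagin--Thom equivalence $D^{man}\simeq MU$ is an equivalence of $E_\infty$ ring spectra, and it extends to a map of $E_\infty$ ring spectra
$$D\to MU.$$
In other words, complex cobordism is an $E_\infty$ retract of the complex cobordism of derived orbifolds.
\end{theorem}
\qed

\section{A method for resolving the singularities of products}\label{s5}

A {\em variety} in this section is a reduced separated scheme of finite type over $\C$. It remains to prove the following result.

\begin{theorem}\label{tres}
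One can assign to every variety $X$ a smooth variety $\Res(X)$ and a proper birational map $\Res(X)\to X$, so that:
\begin{enumerate}
\item the map is an isomorphism over the smooth locus of $X$;
\item $\Res(X')\cong X'\times_X\Res(X)$ over $X'$, for every smooth morphism $X'\to X$;
\item $\Res(X\times Y)\cong\Res(X)\times\Res(Y)$ over $X\times Y$.
\end{enumerate}
\end{theorem}

The isomorphisms are unique, by birationality. Normalization commutes with smooth morphisms and products, so we consider only normal varieties.

It helps to construct slightly more. A {\em polarized resolution} $\fa$ of a normal variety $X$ is a proper birational map $\pi:Y\to X$ with $Y$ smooth, together with an effective $\mathbb Q$-divisor $E$ on $Y$. We require that $E$ lie over the singular locus of $X$ and that $-E$ be $\pi$-ample. Then $\pi$ is an isomorphism over the smooth locus. Put
$$J_m(\fa)=\pi_*\cO_Y(-\lceil mE\rceil)\subset\cO_X.$$
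For sufficiently divisible $m$, the blow-up of $J_m$ is $Y$, with exceptional divisor $mE$. So these ideals determine $\fa$, and polarized resolutions satisfy \'etale descent. The product $\fa\times\fb$ is polarized by the sum of the two divisors, and
$$J_m(\fa\times\fb)=J_m(\fa)\boxtimes J_m(\fb)$$
by the K\"unneth formula.

The {\em centers} of $\fa$ are the generic points of the images in $X$ of the components of $E$. Membership in $J_m(\fa)$ is a condition on the orders of vanishing along these components, so it can be tested at the centers. Consequently,
\begin{equation}\label{ecent}
\text{if $\fa$ and $\fb$ agree at all centers of $\fa$ and of $\fb$, then $\fa=\fb$.}
\end{equation}
Agreement at a point means equality of the stalks of all the ideals $J_m$.

We use functorial resolution in the following form \cite[Theorem 1.2.1]{temkin}. Every reduced noetherian quasi-excellent scheme over $\mathbb Q$ has a sequence of blow-ups, with centers over its singular locus, which ends in a regular scheme. The sequence is compatible with regular morphisms, up to omission of empty blow-ups.

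\begin{lemma}\label{lext}
Let $X$ be normal, let $U\subset X$ be an open set containing the smooth locus, and let $\fa$ be a polarized resolution of $U$. Then $\fa$ extends to $X$, by a rule which commutes with \'etale pullback of the triple $(X,U,\fa)$.
\end{lemma}

\begin{proof}
Let $\eta$ be a generic point of $X\smallsetminus U$, and put $S=Spec\,\cO_{X,\eta}$. Then $\fa$ is defined over $S\smallsetminus\eta$. Let $m$ be the least positive integer such that, over $S\smallsetminus\eta$, the blow-up of $J_m(\fa)$ is $Y$ and its exceptional divisor is $mE$. Let $J$ be the largest ideal on $S$ which extends $J_m(\fa)$. Let $Y_0$ be the blow-up of $J$, and let $E_0$ be its exceptional divisor divided by $m$.

Take the functorial resolution $Y_k\to\dots\to Y_0$. Its centers lie over $\eta$. Let $F_i$ be the exceptional divisor of the $i$-th blow-up. Define $E_i$ as the pullback of $E_{i-1}$ plus $F_i/n_i$, where $n_i$ is the least positive integer for which $-E_i$ is ample over $S$. The pair $\fa_\eta=(Y_k,E_k)$ extends $\fa$ over $S$. An \'etale map induces faithfully flat regular maps of the local schemes $S$, and of their punctured spectra. Hence $m$, $J$, the sequence of blow-ups and the numbers $n_i$ are all compatible with \'etale pullback.

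Call a polarized resolution of an open subset of $X$ {\em admissible} if it agrees with $\fa$ and with the $\fa_\eta$ wherever both are defined, and if each of its centers lies in $U$ or is one of the points $\eta$. Admissibility is an \'etale local condition. By \eqref{ecent}, an open set has at most one admissible resolution. So there is a largest open set $U^+$ which has one. By uniqueness and descent, $U^+$ and its resolution commute with \'etale pullback.

Each $\fa_\eta$ spreads out to an admissible resolution of a neighborhood of $\eta$. Thus $U^+$ contains $U$ and all the points $\eta$. Repeat the construction with $U^+$ in place of $U$. The dimension of the complement drops each time, so we reach $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tres}]
We construct polarized resolutions $\fa_X$ of normal varieties which commute with \'etale maps and products. This suffices, because a smooth morphism to $X$ is locally an \'etale map to $X\times\mathbb A^k$. We may assume that $X$ has pure dimension $n$, and we use induction on $n$. For $n\leq1$, the variety is smooth and there is nothing to do.

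Suppose that the construction has been made in dimensions less than $n$. For a closed point $x$ of such a variety $X$, write $\widehat\cO$ for the completed local ring, $\fm$ for its maximal ideal, and $\widehat J_m(X)$ for the completion of $J_m(\fa_X)$. We record three consequences of the induction hypothesis.

\vspace{2mm}
(i) {\em Every $\C$-algebra isomorphism of such completed local rings preserves the ideals $\widehat J_m$.} By Artin approximation \cite[Corollary 2.6 and its proof]{artin}, the isomorphism agrees modulo any given power of $\fm$ with one induced by a common \'etale neighborhood. So it preserves $\widehat J_m$ modulo every power of $\fm$, and ideals are closed.

\vspace{2mm}
(ii) {\em Suppose that a $\C$-derivation $\xi$ of $\widehat\cO$ does not preserve $\fm$. Then there is an isomorphism $\widehat\cO\cong\widehat\cO_{X',x'}[[t]]$, with $X'$ normal, which takes $\xi$ to a unit multiple of $\partial/\partial t$ and $\widehat J_m(X)$ to $\widehat J_m(X')[[t]]$.} Choose a regular function $t$ vanishing at $x$ such that $\xi(t)$ is a unit, and rescale $\xi$ so that $\xi(t)=1$. Zariski's lemma \cite[Lemma 4]{zariski} states that $\widehat\cO=(Ker\,\xi)[[t]]$. The projection onto $Ker\,\xi$ is
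\begin{equation}\label{ezar}
\sum_{k\geq0}\frac{(-t)^k}{k!}\,\xi^k.
\end{equation}
Now $Ker\,\xi\cong\widehat\cO/(t)$ is the completed local ring of $X'=\{t=0\}$. It is normal, because $\widehat\cO$ is, so $X'$ is normal near $x$. Apply (i) to $X$ and $X'\times\mathbb A^1$.

\vspace{2mm}
(iii) {\em Every $\C$-derivation $\xi$ of $\widehat\cO$ preserves $\widehat J_m$.} If $\xi$ preserves $\fm$, apply (i) to the automorphisms $\exp(a\xi)$, $a\in\C$, and differentiate. These automorphisms are defined because the rings $\widehat\cO/\fm^k$ are finite-dimensional. If $\xi$ does not preserve $\fm$, use (ii).

\vspace{3mm}
The main point is that different product decompositions prescribe the same resolution. Let $Z$ be a variety of dimension $n$ with \'etale maps to $X_1\times X_2$ and to $X_3\times X_4$, where all $X_i$ are normal of positive dimension. Let $\fa$ and $\fb$ be the pullbacks of $\fa_{X_1}\times\fa_{X_2}$ and $\fa_{X_3}\times\fa_{X_4}$. We claim that
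\begin{equation}\label{eab}
\fa=\fb.
\end{equation}

A center of $\fa$ lies over the generic point of a subvariety $C\times X_2$ or $X_1\times C$, where we may take the $X_i$ irreducible. Its closure therefore contains a closed point $z$ at which one of the two factors is smooth. The same holds for $\fb$. At such a point, $\widehat\cO_{Z,z}$ has a derivation which does not preserve the maximal ideal. By \eqref{ecent}, it suffices to prove $\widehat J_m(\fa)=\widehat J_m(\fb)$ at every closed point $z$ with this property.

Pull functions back from $X_i$, apply the derivation, and restrict to the copy of $X_i$ through $z$. For at least one of $i=1,2$, this gives a derivation on $X_i$ which does not preserve the maximal ideal. Say it does for $i=1$. Apply (ii) to $X_1$, and put $Z'=X_1'\times X_2$, a variety of dimension $n-1$. Multiplicativity in dimension $n-1$ gives
$$\widehat\cO_{Z,z}=\widehat\cO_{Z'}[[t']],\qquad\widehat J_m(\fa)=\widehat J_m(Z')[[t']].$$
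In the same way, the second decomposition gives
$$\widehat\cO_{Z,z}=\widehat\cO_{Z''}[[t'']],\qquad\widehat J_m(\fb)=\widehat J_m(Z'')[[t'']].$$
A derivation of $\widehat\cO_{Z'}[[t']]$ is a multiple of $\partial/\partial t'$ plus a power series in $t'$ whose coefficients are derivations of $\widehat\cO_{Z'}$. By (iii), $\widehat J_m(\fa)$ is therefore preserved by all derivations, and so is $\widehat J_m(\fb)$.

Choose $t$ in the maximal ideal such that both $\partial t/\partial t'$ and $\partial t/\partial t''$ are units. Then both maps
$$\widehat\cO_{Z'}\to\widehat\cO_{Z,z}/(t)\leftarrow\widehat\cO_{Z''}$$
are isomorphisms. By (i), our two ideals have the same image modulo $t$. Take a derivation $\xi$ with $\xi(t)=1$. By \eqref{ezar}, an ideal preserved by $\xi$ contains all the coefficients of its elements in the expansion $(Ker\,\xi)[[t]]$. Such an ideal is determined by its image modulo $t$. This proves \eqref{eab}.

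\vspace{3mm}
Now let $X$ be normal of dimension $n\geq2$. Consider the \'etale maps $Z\to X$ for which $Z$ is also \'etale over a product of two normal varieties of positive dimension. Let $U\subset X$ be the union of their images. This open set contains the smooth locus, and its formation commutes with \'etale maps. By \eqref{eab}, the product resolutions agree on overlaps, so they descend to a polarized resolution of $U$.

Let $\fa_X$ be its extension given by Lemma \ref{lext}. This commutes with \'etale maps. If $X=X_1\times X_2$ with factors of positive dimension, then $U=X$ and $\fa_X=\fa_{X_1}\times\fa_{X_2}$. Products with a factor of dimension $0$ are disjoint unions. The induction is complete.
\end{proof}

\vspace{3mm}
\noindent
{\bf Example 1:} Let $X$ and $Y$ have isolated singular points $x$ and $y$. The fiber of $\Res(X\times Y)$ over $(x,y)$ has codimension at least $2$. A procedure which begins by blowing up the worst point $(x,y)$ creates a divisor over it, and so cannot satisfy (3) of Theorem \ref{tres}. Our construction goes in the opposite order. It first treats the open set on which the answer is forced, and it makes new blow-ups only over the complement.

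\vspace{5mm}
\noindent
{\bf Example 2:} For a finite group $G$, taking the quotient of a derived zero locus by $G$ gives a map $(MU_G)_*\to D_*$. Induction does not change the quotient, and external products go to cartesian products. So Theorem \ref{tmain} yields $MU_*$-linear maps
$$\textstyle\int_G:(MU_G)_*\to MU_*,$$
which are the identity for the trivial group and satisfy
$$\textstyle\int_G tr_H^G(x)=\int_Hx,\qquad\int_{G\times H}(x\times y)=\int_Gx\cdot\int_Hy.$$
Maps satisfying the first relation are provided by \cite{ab}; the product formula is what we add. For $G\neq1$, we have $\int_G1=0$. Indeed, $[*/G]$ has a chart with $V=W=0$, and its free part is empty.

\vspace{5mm}
\noindent
{\bf Comment:} The map \eqref{ec} contains more information than Theorem \ref{tmain}. It gives fundamental classes on the coarse spaces themselves, for families which need not be proper, coherently under restriction, base change and products. To obtain Floer homotopy types over $MU$, as envisaged in \cite{ab}, one must still apply these classes to flow categories of derived orbifolds with corners. We have not carried out that step here.

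\end{document}
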